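\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\E{{\mathcal E}}
\def\G{{\mathcal G}}
\def\O{{\mathcal O}}
\def\V{{\mathcal V}}
\def\W{{\mathcal W}}
\def\Y{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\m{{\mathfrak m}}
\def\e{\varepsilon}
\def\reg{{\mathrm{reg}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mor}{Mor}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\title[Nef anti-canonical divisors without $F$-purity of fibers]{The structure of varieties with nef anti-canonical divisors without $F$-purity of fibers}
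\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of positive characteristic with nef anti-canonical divisor. We prove that every separable rational fibration from $X$ to a non-uniruled variety is represented by an equidimensional morphism onto a variety with numerically trivial canonical divisor, and that this morphism is a fiber bundle over a smooth stack. This is a counterpart of the structure theorem of Cao and H\"oring. It holds in every dimension and every positive characteristic, and the fibers need not be $F$-pure or even normal.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$, and assume that $-K_X$ is nef. Since the work of Koll\'ar, Miyaoka and Mori \cite{KMM92}, it has been known that positivity of $-K_X$ restricts the varieties dominated by $X$. Over $\mathbb C$, Q.~Zhang \cite{Zha05} showed that the base of the maximal rationally connected (MRC) fibration of $X$ has Kodaira dimension zero, and Cao \cite{Cao19} showed that the Albanese morphism is locally trivial. The structure of $X$ was then determined by Cao and H\"oring \cite{CH19}: the MRC fibration, which a priori is only a rational map, can be chosen to be a locally trivial morphism onto a smooth variety with numerically trivial canonical divisor. See \cite{CCM21,MW25} for extensions to klt pairs.

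In characteristic $p>0$, the general fiber of a fibration of $X$ can be very singular, and the positivity theorems for direct images then fail. Ejiri \cite{Eji16} proved that if $f:X\to Y$ is a surjective morphism to a smooth projective variety and its geometric generic fiber is $F$-pure, then $-K_Y$ is pseudo-effective. Under hypotheses of the same kind, Ejiri and Gongyo \cite{EG19} bounded the Iitaka dimension of $-K_X$, and Patakfalvi and Zdanowicz \cite{PZ}, Ejiri \cite{Eji23} and Y.~Zhang \cite{Zha26} obtained isotriviality theorems for morphisms with nef relative anti-canonical divisor. For morphisms to abelian varieties, the hypothesis on the fibers was removed by Ejiri and Patakfalvi \cite{EP23}, who proved the surjectivity of the Albanese morphism, and by Fan and L.~Zhang \cite{FZ26}, who proved its local triviality after an isogeny. These two proofs use the geometry of abelian varieties.

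In this paper we treat rational maps to arbitrary non-uniruled varieties. A \emph{rational fibration} is a dominant rational map $f:X\dashrightarrow Y$ such that $k(Y)$ is algebraically closed in $k(X)$. It is \emph{separable} if $k(X)/k(Y)$ is separable. From now on, $k$ has characteristic $p>0$. Our main theorem is the following.

\begin{thm}[Theorems \ref{thm:flat} and \ref{thm:bundle}]\label{thm:main}
Let $X$ be a smooth projective variety with $-K_X$ nef, and let $f:X\dashrightarrow Y$ be a separable rational fibration to a non-uniruled variety. After replacing $Y$ by a suitable normal projective birational model, $f$ is a morphism $g:X\to Y$ with the following properties.
\begin{itemize}
\item[$(1)$] Every fiber of $g$ is irreducible of dimension $\dim X-\dim Y$. The variety $Y$ is $\Q$-factorial and $K_Y\equiv0$.
\item[$(2)$] The morphism $g$ factors as $X\to\Y\to Y$, where $\Y$ is a smooth proper algebraic stack with finite diagonal, $X\to\Y$ is a fiber bundle, and $\Y\to Y$ is the coarse moduli map and is an isomorphism over $Y_\reg$.
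\item[$(3)$] If a general fiber $F$ satisfies $\chi(F,\O_F)=\pm1$, then $Y$ is smooth and $g$ is a fiber bundle.
\end{itemize}
\end{thm}

Here a \emph{fiber bundle} is a morphism which becomes a product after an fppf base change. The bundle in (2) is defined by an algebra of numerically flat vector bundles.

Every variety has a largest non-uniruled rational quotient. Over $\mathbb C$ it is the base of the MRC fibration \cite{GHS03}, and then $\chi(F,\O_F)=1$, so (3) corresponds to the theorem of Cao and H\"oring. In characteristic $p$ the stack cannot be avoided, even for an MRC fibration with smooth general fibers (Example \ref{eg}). Non-normal fibers also occur, as quasi-hyperelliptic surfaces show. We do not treat inseparable fibrations. Separability is automatic if $\dim Y=1$, or if $\dim X\le3$ and $p\ge5$ (Remark \ref{rem:sep}).

The next two theorems are consequences of the main theorem. For a non-uniruled base, the first one weakens the $F$-purity hypothesis of \cite{Eji16} to separability, and strengthens the conclusion to local triviality.

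\begin{thm}[Corollary \ref{cor:mor}]
Let $f:X\to Y$ be a separable morphism between smooth projective varieties with $f_*\O_X=\O_Y$. If $-K_X$ is nef and $Y$ is not uniruled, then $K_Y\equiv0$ and $f$ is a fiber bundle.
\end{thm}

\begin{thm}[Corollary \ref{cor:nu}]\label{thm:nu}
In the situation of Theorem \ref{thm:main}, the numerical dimension of $-K_X$ is at most $\dim X-\dim Y$.
\end{thm}

Theorem \ref{thm:nu} is a positive characteristic version of the answer given in \cite{EG19,CCM21} to a question of Hacon and McKernan.

The proof replaces $F$-purity of the fibers by the absence of rational curves in the base. We consider divisors $A-sB$, where $A$ is ample and $B$ comes from the base. In Section \ref{sec:inv} we show that $A-sB$ stays non-negative on horizontal curves for as long as it is big. This combines Frobenius adjunction with bend and break. The combination, and the way of cutting down by powers of sections modulo $\m^{[q]}$, are modeled on the work of Cascini, Tanaka and Xu \cite{CTX15}. At the threshold we obtain a movable curve class on which every finite cover of $X$ has non-negative canonical degree. By a recent theorem of Jovinelly, Lehmann and Riedl \cite{JLR26a}, semistability for this class is preserved by Frobenius. In Section \ref{sec:trace} we deduce that the trace argument of \cite{Eji16} needs only the \emph{regularity} of the generic fiber. The passage to numerical flatness and local triviality in Section \ref{sec:main} follows the general plan of \cite{Cao19,CH19,PZ,Zha26}. Resolution of singularities is not used.

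\subsection{Notation}
A \emph{variety} is an integral separated scheme of finite type over $k$. An open subset is \emph{big} if its complement has codimension at least two. We write $F^e$ for the $e$-th absolute Frobenius morphism and set $q=p^e$. A Cartier divisor and its pullbacks are often denoted by the same letter.

We use the duality between pseudo-effective divisors and movable curves (\cite{BDPP13}; see \cite[Theorem 2.22]{FL17} for arbitrary characteristic) in the following form. Over an uncountable field, an $\R$-Cartier divisor on a projective variety is pseudo-effective if it is non-negative on every curve through a very general point.

\section{Bend and break over a non-uniruled variety}\label{sec:bb}

In Sections \ref{sec:bb}--\ref{sec:trace} we assume that $k$ is uncountable. Then a very general point of a non-uniruled projective variety lies on no rational curve. The purpose of this section is to prove a variant of the theorem of Miyaoka and Mori \cite{MM86} in which curves may meet the singular locus.

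\begin{lem}\label{lem:def}
Let $Z$ be a normal projective variety of dimension $z$. There are a birational morphism $\beta:Z'\to Z$ from a normal projective variety and a Cartier divisor $K'$ on $Z'$ with $\beta_*K'\sim K_Z$ which have the following property. If $h':C\to Z'$ is a morphism from a smooth projective curve of genus $\gamma$, and the image of $h:=\beta h'$ meets $Z_\reg$, then
$$\dim_{[h]}\Mor(C,Z)\ge -K'\cdot C+z(1-\gamma).$$
\end{lem}

\begin{proof}
Embed $Z$ in a projective space $\mathbb P$ with ideal sheaf $I$. Choose $\beta$, an isomorphism over $Z_\reg$, such that $\mathcal C:=\beta^*(I/I^2)/(\text{torsion})$ is locally free. Set $K':=\beta^*K_{\mathbb P}-c_1(\mathcal C)$. By adjunction, $\beta_*K'\sim K_Z$.

Let $\mathbb L_Z$ be the cotangent complex. The deformations of $h$ have tangent and obstruction spaces $\mathrm{Ext}^i(Lh^*\mathbb L_Z,\O_C)$ for $i=0,1$ \cite[III.2.2]{Ill71}. Since $\mathcal Hom(h^*(I/I^2),\O_C)={h'}^*\mathcal C^*$, these are the groups $\mathbb H^0$ and $\mathbb H^1$ of the complex $[h^*T_{\mathbb P}\to {h'}^*\mathcal C^*]$. Its differential is generically surjective, so $\mathbb H^2=0$. Hence the dimension is at least $\chi(h^*T_{\mathbb P})-\chi({h'}^*\mathcal C^*)$, which is the stated number.
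\end{proof}

\begin{defn}
Let $\psi:Z\to T$ be a surjective morphism of projective varieties. A subvariety of $Z$ is \emph{horizontal} if it dominates $T$. An $\R$-Cartier divisor $L$ on $Z$ is \emph{horizontally nef} if there is a dense open subset $U\subseteq T$ such that $L\cdot C\ge0$ for every curve $C$ meeting $\psi^{-1}(U)$.
\end{defn}

A horizontally nef divisor is pseudo-effective on every horizontal subvariety.

\begin{prop}\label{prop:bb}
Let $\psi:Z\to T$ be a surjective morphism of projective varieties, where $Z$ is normal of dimension at most $n$ and $T$ is not uniruled. Let $L=A-\psi^*D$ be horizontally nef, where $A$ is a $\psi$-ample Cartier divisor and $D$ is a $\Q$-Cartier divisor. Then, in the notation of Lemma \ref{lem:def}, $K'+2n\beta^*L$ is pseudo-effective.
\end{prop}

\begin{proof}
Suppose not. Then there is a curve $h':C\to Z'$ through a very general point such that
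$$-K'\cdot C>2n\,L\cdot C\ge0.$$
We may assume that this point lies over $Z_\reg$, and that its image $y\in T$ is in $U$ and lies on no rational curve. Let $h_e:C_e\to Z$ be the composite of $\beta h'$ with the $k$-linear Frobenius morphism of degree $q$. Set $b:=\lfloor -qK'\cdot C/z\rfloor-\gamma$. For $e\gg0$ we have $b>2q\,L\cdot C$.

Choose $b$ points of $C_e$, one of which lies over $y$. By Lemma \ref{lem:def}, $h_e$ moves in a non-constant irreducible one-parameter family which fixes the images of these points. The induced family of morphisms to $T$ is constant, since otherwise there is a rational curve through $y$ \cite[Proposition 3.1]{Deb01}. Hence the family maps into an irreducible component $Z_1$ of $\psi^{-1}(\psi(h_e(C_e)))$.

Every curve in $Z_1$ is contracted by $\psi$ or meets $\psi^{-1}(y)$, so $L|_{Z_1}$ is nef. Let $H$ be ample and let $0<\e\ll1$ be rational. By bend and break with a degree bound \cite[Proposition 3.5]{Deb01}, there is a rational curve $R\subseteq Z_1$ with
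$$(L+\e H)\cdot R\le \frac{2q\,(L+\e H)\cdot C}{b}<1.$$
By the choice of $y$, the curve $R$ is contracted by $\psi$. Thus $L\cdot R=A\cdot R\ge1$, a contradiction.
\end{proof}

Taking $Z=T$ and $L=0$, we obtain the following.

\begin{cor}\label{cor:psef}
If $T$ is a normal non-uniruled projective variety and $H$ is an ample $\Q$-divisor, then $K_T+H$ is $\Q$-linearly equivalent to an effective $\Q$-Weil divisor.
\end{cor}

\section{Horizontal nefness and a numerical invariant}\label{sec:inv}

In this section we fix the setting and show that two thresholds coincide.

\begin{notation}\label{not:main}
Let $f:X\dashrightarrow Y$ be as in Theorem \ref{thm:main}, with $Y$ projective. Set $K:=k(Y)$, $n:=\dim X$, $d:=\dim Y$ and $r:=n-d$, and assume that $d,r>0$.

The exceptional locus of the normalized graph of $f$ over $X$ is a union of divisors. Each of them is covered by rational curves contracted in $X$ \cite[VI.1]{Kol96}. These curves are not contracted in $Y$, so no such divisor dominates $Y$. Thus $f$ restricts to a flat projective morphism from an open subset of $X$ onto an open subset $Y^\circ\subseteq Y$. Its generic fiber $X_\eta$ is regular and geometrically integral.

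Let $T$ be the normalization in $K$ of the closure of the image of $Y^\circ\to\mathrm{Hilb}(X)$. Let $\Gamma\subseteq X\times T$ be the universal family, with projections $\pi:\Gamma\to X$ and $\varphi:\Gamma\to T$. Then $\varphi$ is flat, $\Gamma$ is integral, and $\pi$ is an isomorphism near $X_\eta$.

Set $X':=X_\eta\otimes_Kk(X)$. Since $k(X)/K$ is separable, $X'$ is a regular projective variety over the $F$-finite field $k(X)$. Its canonical sheaf $\omega_{X'}$ is the pullback of $\omega_X$. Fix a very ample divisor $A$ on $X$ such that the following hold for all $i,j\ge0$.
\begin{itemize}
\item[(A1)] $H^0(X,A-jK_X)$ spans $H^0(X_\eta,A-jK_X)$ over $K$.
\item[(A2)] The map $H^0(X_\eta,A)^{\otimes i}\otimes H^0(X_\eta,A-jK_X)\to H^0(X_\eta,(i+1)A-jK_X)$ is surjective.
\item[(A3)] $H^1(X',\mathcal B(p^i(A-K_X)))=0$, where $\mathcal B$ is the kernel of the trace $F_*\omega_{X'}\to\omega_{X'}$.
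\end{itemize}
Since $-K_X$ is nef, every large multiple of a very ample divisor has these properties by Fujita's vanishing theorem. For (A1), apply it to the ideal sheaf and the structure sheaf of one general closed fiber. For (A2), combine it with Castelnuovo--Mumford regularity.

Let $B$ be the pullback of $\O(1)$ under the morphism which sends $y\in T$ to the Chow form of the cycle $[\Gamma_y]$ with respect to $A$. It is a non-trivial free Cartier divisor on $T$. Set $a:=(r+1)(A^r\cdot X_\eta)$. By \cite[Theorem 4]{KM76}, $c_1(\varphi_*\O_\Gamma(mA))$ is a polynomial in $m\gg0$ with leading term $m^{r+1}B/(r+1)!$. Therefore
\begin{equation}\label{eq:KM}
\lim_{m\to\infty}\frac{c_1(\varphi_*\O_\Gamma(mA))}{m\cdot\rk\varphi_*\O_\Gamma(mA)}=\frac Ba
\quad\text{and}\quad
(A-sB)^{r+1}\cdot\Gamma_C=(1-as)\,B\cdot C
\end{equation}
for every $s\in\R$ and every smooth projective curve $C\to T$, where $\Gamma_C:=\Gamma\times_TC$. We put $L_s:=\pi^*A-s\varphi^*B$ and $B_X:=\pi_*\varphi^*B$, and fix a basis $\{b_\lambda\}$ of $H^0(T,B)$.
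\end{notation}

\begin{defn}
For a horizontal subvariety $V\subseteq\Gamma$, we define
\begin{align*}
t(V)&:=\sup\{s\mid L_s|_V\text{ is big}\},\\
t&:=\sup\{s\mid L_s\text{ is horizontally nef}\}.
\end{align*}
\end{defn}

Since $A|_V$ is big and $B|_V$ is free and non-trivial, we have $0<t(V)<\infty$. The divisor $L_s$ is horizontally nef for every $s<t$.

\begin{lem}\label{lem:t}
Let $V\subseteq\Gamma$ be a horizontal subvariety.
\begin{itemize}
\item[$(1)$] We have $t\le t(V)$, and equality holds for some $V$.
\item[$(2)$] Let $\nu:Z\to\bar Z$ be the birational morphism between the normalizations of $V$ and $\pi(V)$, and let $s>0$ be rational. If $\nu_*L_s$ is $\Q$-linearly equivalent to an effective divisor, then $s\le t(V)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The inequality holds because $L_s|_V$ is pseudo-effective for $s<t$ and big for $s=0$. For $s>t$, let $N_s$ be the closure of the union of all $L_s$-negative curves. It dominates $T$. The union of its horizontal components decreases as $s$ decreases to $t$, so it is eventually constant. Let $V$ be one of its components. For $s>t$ close to $t$, the $L_s$-negative curves in $V$ are dense in $V$, so $L_s|_V$ is not big. Hence $t(V)\le t$.

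(2) Let $v\ne0$ be a section of $\nu_*(mA-m'B)$, where $m'/m=s$. For every $\lambda$ we have $vb_\lambda^{m'}\in H^0(\bar Z,mA)=H^0(Z,mA)$. The $b_\lambda$ have no common zero on $Z$, so $v\in H^0(Z,mL_s)$.
\end{proof}

\begin{thm}\label{thm:threshold}
We have $t=t(\Gamma)$. The divisor $A-tB_X$ on $X$ is pseudo-effective and not big.
\end{thm}

\begin{proof}
The second assertion follows from the first and Lemma \ref{lem:t} (2). To prove the first, choose a horizontal subvariety $V$ which is maximal with $t(V)=t$, and suppose that $V\ne\Gamma$. Let $(R,\m)$ be the local ring of $X$ at the generic point $\xi$ of $\pi(V)$, and set $c:=\dim R>0$. Trivializing $A$ and $B$ at $\xi$, we regard their sections as elements of $R$. The $b_\lambda$ are then units.

\setcounter{step}{0}
\begin{step}
We construct a system of parameters $u_1,\dots,u_c$ of $R$, positive integers $m_i,m_i'$ with $m_i'>tm_i$, and sections $s_{i\lambda}\in H^0(X,m_iA)$ such that
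\begin{equation}\label{eq:cong}
s_{i\lambda}\equiv u_ib_\lambda^{m_i'}\pmod{(u_1,\dots,u_{i-1})}\quad\text{for all }\lambda.
\end{equation}

Suppose that $J=(u_1,\dots,u_{i-1})$ has been constructed, with $i\le c$. Its minimal primes correspond to subvarieties $W_l\subseteq X$ which strictly contain $\pi(V)$. Their strict transforms $W_l'\subseteq\Gamma$ satisfy $t(W_l')>t$ by the maximality of $V$. Choose a rational number $s$ with $t<s<\min_l t(W_l')$. For sufficiently large and divisible $m$, there are non-zero sections $v_l\in H^0(W_l',mL_s)$. Then $v_lb_\lambda^{ms}\in H^0(W_l',mA)$.

Independently of $m$, choose $m_0$ and sections $g_l,g_l'\in H^0(X,m_0A)$, non-zero on $W_l$, as follows. The section $g_l$ multiplies $\pi_*\O_{W_l'}$ into $\O_{W_l}(m_0A)$, and $g_l'$ vanishes on $\pi(V)$ and on $W_{l'}$ for all $l'\ne l$. By Serre vanishing, $g_lv_lb_\lambda^{ms}$ lifts from $W_l$ to $X$ for $m\gg0$. Multiply a lift by $g_l'$ and sum over $l$. This gives $s_\lambda\in H^0(X,(m+2m_0)A)$.

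Fix one index $\lambda_0$ and set $u:=s_{\lambda_0}/b_{\lambda_0}^{ms}\in\m$. Then $u$ lies in no minimal prime of $J$, and $s_\lambda\equiv ub_\lambda^{ms}$ modulo $\sqrt J$. Moreover $ms>t(m+2m_0)$ for $m\gg0$. Raising $u$ and the $s_\lambda$ to a large power of $p$, we obtain $u_i$ and $s_{i\lambda}$.
\end{step}

\begin{step}
We prove an adjunction inequality on $\bar Z$, where $\nu:Z\to\bar Z$ is as in Lemma \ref{lem:t}.

Given $q$, choose $j_1,\dots,j_c$ successively, each as large as possible, such that $u_1^{j_1}\cdots u_i^{j_i}\notin\m^{[q]}$. Then
\begin{equation}\label{eq:kill}
(u_1,\dots,u_i)\cdot u_1^{j_1}\cdots u_i^{j_i}\subseteq\m^{[q]}\quad\text{for all }i.
\end{equation}
Since $R$ is regular and $\m^{[q]}\subseteq\m^q$, we have $j_1\to\infty$ as $q\to\infty$. Set
$$w:=\prod u_i^{j_i},\qquad N:=\sum j_im_i,\qquad N':=\sum j_im_i'.$$

A fixed power of $\m$ lies in $(u_1,\dots,u_c)$, and $\m$ is generated by global sections of a fixed multiple of $A$. Hence there are an integer $N_0$, independent of $q$, and a section $h\in H^0(X,N_0A)$ such that $hw$ generates the socle of $R/\m^{[q]}$. Set
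$$\sigma_\lambda:=h\prod_is_{i\lambda}^{j_i}\in H^0(X,(N+N_0)A).$$
By \eqref{eq:cong} and \eqref{eq:kill}, we have $\sigma_\lambda\equiv hwb_\lambda^{N'}$ modulo $\m^{[q]}$.

Consider the maps
$$\Tr^e(\sigma_\lambda\cdot\,):F^e_*\O_X\bigl((1-q)K_X-(N+N_0)A\bigr)\to\O_X.$$
By Fedder's lemma \cite{Fed83}, applied to $R$, they preserve the prime ideal of $\pi(V)$ and induce non-zero maps on $\pi(V)$. The induced maps depend only on $\sigma_\lambda$ modulo $\m^{[q]}$. They extend to the normalization $\bar Z$ \cite[Lemma 8.1]{Sch09}. By duality they correspond to non-zero sections
$$\theta_\lambda\in H^0\bigl(\bar Z,(1-q)K_{\bar Z}+(q-1)K_X+(N+N_0)A\bigr),$$
and $\theta_\lambda/b_\lambda^{N'}$ is independent of $\lambda$. The divisors $\nu_*\mathrm{div}(b_\lambda)$ have no common component. Therefore
\begin{equation}\label{eq:adj}
(1-q)K_{\bar Z}+(q-1)K_X+(N+N_0)A-N'\nu_*B
\end{equation}
is linearly equivalent to an effective Weil divisor on $\bar Z$.
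\end{step}

\begin{step}
We obtain a contradiction. Let $s<t$ and $\e>0$ be rational. By Proposition \ref{prop:bb} for $Z\to T$, and since $A|_Z$ is big, the divisor
$$K_{\bar Z}+(2n+\e)A-2ns\,\nu_*B$$
is $\Q$-linearly equivalent to an effective divisor. So is the ample divisor $A-(q-1)K_X$ on $\bar Z$. Add $q-1$ times the former and one copy of the latter to \eqref{eq:adj}. Both canonical divisors cancel, and Lemma \ref{lem:t} (2) gives
$$\frac{N'+2n(q-1)s}{N+N_0+1+(q-1)(2n+\e)}\le t(V)=t.$$
Letting $s\to t$ and $\e\to0$, we get $N'-tN\le t(N_0+1)$. But $N'-tN\ge j_1(m_1'-tm_1)$, which tends to infinity with $q$.\qedhere
\end{step}
\end{proof}

\section{Trace maps and slopes of direct images}\label{sec:trace}

We keep Notation \ref{not:main}. Let $X_0\subseteq X$ be the big open subset over which $\pi$ is an isomorphism. The induced morphism $f_0:X_0\to T$ is flat, so its image $T_0$ is open and regular. Let $M$ be the closure of $f_0^*K_{T_0}$ in $X$. By Corollary \ref{cor:psef}, $M$ is pseudo-effective.

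For a divisor $D$ on $X$, the sheaf $f_{0*}\O_{X_0}(D)$ on $T_0$ is coherent. Indeed, it is torsion free of some finite rank $\rho$. Its pullback to the $\rho$-fold fiber power of $X_0$ over $T_0$ maps to $\bigoplus_i\mathrm{pr}_i^*\O(D)$ by evaluation. This map is injective, because $X_\eta$ is geometrically integral. Coherence follows by faithfully flat descent.

We denote by $\W(D)$ the reflexive sheaf on $X$ which extends $(f_0^*f_{0*}\O_{X_0}(D))^{**}$, and set $\W_m:=\W(mA)$. The generic stalk of $\W(D)$ is $H^0(X',D)$. There are multiplication maps between these sheaves, and evaluation maps $\W(D)\to\O_X(D)$.

A class $\alpha\in N_1(X)_\R$ is \emph{movable} if it is non-negative on effective divisors. The slope of a torsion free sheaf $\G$ with respect to $\alpha$ is $c_1(\G)\cdot\alpha/\rk\G$. We need the following results of Jovinelly, Lehmann and Riedl.

\begin{thm}[{\cite[Theorem 3.3]{JLR26a}, \cite[Section 5]{JLR26b}}]\label{thm:JLR}
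Let $\alpha$ be a movable class on $X$. Assume that $(K_{X_1}-h^*K_X)\cdot h^*\alpha\ge0$ for every finite purely inseparable cover $h:X_1\to X$ of height one with $X_1$ normal. Then Frobenius pullbacks and reflexive tensor products of $\alpha$-semistable sheaves are $\alpha$-semistable.
\end{thm}

In particular, the minimal slope $\mu_{\min}$ is then additive on reflexive tensor products.

\begin{prop}\label{prop:ss}
Let $\alpha\ne0$ be a movable class with $(A-tB_X)\cdot\alpha=0$. Then the following hold.
\begin{itemize}
\item[$(1)$] $K_X\cdot\alpha=M\cdot\alpha=0$.
\item[$(2)$] There is a real number $\mu$ such that $\W_m$ is $\alpha$-semistable of slope $m\mu$ for every $m>0$.
\item[$(3)$] $a^{-1}B_X\cdot\alpha\le\mu\le A\cdot\alpha$.
\end{itemize}
\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}
We check the hypothesis of Theorem \ref{thm:JLR}. Let $h:X_1\to X$ be a finite surjective morphism from a normal variety. Apply Proposition \ref{prop:bb} to the normalization of $\Gamma$ in $k(X_1)$ and to $L_s$, for rational $s<t$. Push forward to $X$ and let $s\to t$. We find that
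$$h_*K_{X_1}+2n(\deg h)(A-tB_X)$$
is pseudo-effective. Hence $K_{X_1}\cdot h^*\alpha\ge0$. Taking $h=\mathrm{id}$ and using the nefness of $-K_X$, we get $K_X\cdot\alpha=0$. So the hypothesis holds.
\end{step}

\begin{step}
Let $0\ne u\in H^0(X',mA)$. We show that, for $e\gg0$, the absolute trace map
\begin{equation}\label{eq:abs}
\Tr^e(u\cdot\,):H^0\bigl(X',(1-q)K_X+(q-m)A\bigr)\to H^0(X',A)
\end{equation}
is surjective. Since $X'$ is regular, there is an $e_1$ such that $F^{e_1}_*\omega_{X'}(-\mathrm{div}\,u)\to\omega_{X'}$ is surjective. After twisting by $p^{e-e_1}(A-K_X)$ with $e\gg0$, it is surjective on global sections by Serre vanishing. By (A3), each trace map
$$H^0\bigl(X',\omega_{X'}(p^{i+1}(A-K_X))\bigr)\to H^0\bigl(X',\omega_{X'}(p^{i}(A-K_X))\bigr)$$
is surjective. The map \eqref{eq:abs} is a composite of these maps.
\end{step}

\begin{step}
We prove (1) and (2). Push the trace of the relative Frobenius morphism of $f_0$ \cite[Section 2]{Eji16} forward to $T_0$, and pull it back to $X$. This gives
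$$\Phi_e:\W\bigl((1-q)K_X+qA\bigr)\otimes\O_X((q-1)M)\to F^{e*}\W_1.$$
This map need not be generically surjective. However, the absolute trace of $X'$ is the composite of the generic stalk of $\Phi_e$ with
$$\mathrm{id}\otimes\tau:H^0(X',A)\otimes_{k(X)}F^e_*k(X)\to H^0(X',A),$$
where $\tau:F^e_*k(X)\to k(X)$ is a trace map of the field. Let $\mathcal Q$ be any non-zero torsion free quotient of $\W_1$. The map $\mathrm{id}\otimes\tau$ commutes with passage to this quotient. So by Step 2, the composite of $\Phi_e$ with $F^{e*}\W_1\to F^{e*}\mathcal Q$ is non-zero on the multiples of $u$.

Set $\mu:=\mu_{\min}(\W_1)$, and let $\mathcal Q$ be a semistable quotient of slope $\mu$. Let $\mathcal U\subseteq\W_m$ be the maximal destabilizing subsheaf, and take $u$ in its generic stalk. By (A2), for $e\gg0$ we obtain a non-zero map
$$\mathcal U\otimes\W_1^{\otimes(q-m-1)}\otimes\W\bigl(A-(q-1)K_X\bigr)\otimes\O_X((q-1)M)\to F^{e*}\mathcal Q.$$
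The third factor is generically globally generated by (A1), so its minimal slope is non-negative. The target is semistable of slope $q\mu$. Therefore
$$\mu_{\max}(\W_m)+(q-1)M\cdot\alpha\le(m+1)\mu.$$
Since $M$ is pseudo-effective and $q$ is arbitrarily large, we get $M\cdot\alpha=0$ and $\mu_{\max}(\W_m)\le(m+1)\mu$.

The map $\mathcal U^{\otimes l}\to\W_{lm}$ is non-zero because $X'$ is integral. Hence $l\mu_{\max}(\W_m)\le(lm+1)\mu$ for all $l$, and so $\mu_{\max}(\W_m)\le m\mu$. On the other hand, $\W_1^{\otimes m}\to\W_m$ is generically surjective, so $\mu_{\min}(\W_m)\ge m\mu$.
\end{step}

\begin{step}
We prove (3). The evaluation map $\W_1\to\O_X(A)$ gives $\mu\le A\cdot\alpha$. For $m\gg0$, the sheaf $f_0^*\varphi_*\O_\Gamma(mA)$ is a subsheaf of $\W_m|_{X_0}$ of the same rank. Comparing first Chern classes and using \eqref{eq:KM}, we obtain the other inequality.\qedhere
\end{step}
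\end{proof}

\section{Main theorem}\label{sec:main}

In this section we prove Theorem \ref{thm:main} and its corollaries. The field $k$ is again any algebraically closed field of characteristic $p$. If $\dim Y=0$ there is nothing to prove. If $\dim Y=\dim X$, then $K_X\equiv0$ by Corollary \ref{cor:psef}, and we take $g=\mathrm{id}$. So we use Notation \ref{not:main}.

A vector bundle is \emph{numerically flat} if it and its dual are nef. We use the following results of Langer on a smooth projective variety of dimension $n$ with an ample divisor $H$.
\begin{itemize}
\item[(L1)] A strongly $H$-semistable torsion free sheaf with $c_1\equiv0$ satisfies $c_2\cdot H^{n-2}\ge0$ \cite[Theorem 3.2]{Lan04}.
\item[(L2)] If such a sheaf is reflexive and $c_2\cdot H^{n-2}=0$, then it is a numerically flat vector bundle \cite[Theorem 4.1 and Proposition 5.1]{Lan11}.
\item[(L3)] Kernels and cokernels of maps between numerically flat bundles are numerically flat. With the fiber at a closed point, these bundles form a neutral Tannakian category \cite[Sections 5 and 6]{Lan11}.
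\end{itemize}

\begin{thm}\label{thm:flat}
With Notation \ref{not:main}, the following hold.
\begin{itemize}
\item[$(1)$] The divisor $B_X$ is free. The fibration $g:X\to Y$ defined by its multiples is equidimensional and birationally equivalent to $f$.
\item[$(2)$] The variety $Y$ is $\Q$-factorial and $K_Y\equiv0$.
\item[$(3)$] The divisor $P:=aA-B_X$ is nef and $g$-ample. For every $m>0$, the sheaf $\E_m:=(g^*g_*\O_X(mP))^{**}$ is a numerically flat vector bundle.
\end{itemize}
\end{thm}

\begin{proof}
The hypotheses and constructions are compatible with extensions of the algebraically closed field $k$, and the conclusions descend. So we may assume that $k$ is uncountable.

\setcounter{step}{0}
\begin{step}
We show that $t=1/a$. By Theorem \ref{thm:threshold}, there is a class $\alpha$ as in Proposition \ref{prop:ss}. Since $tB_X\cdot\alpha=A\cdot\alpha>0$, part (3) of that proposition gives $t\ge1/a$.

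The divisor $L_t$ is $\varphi$-ample, and it is non-negative on every curve which meets a very general fiber of $\varphi$. Hence it is nef on the variety $\Gamma_C$, where $C\subseteq T$ is a very general complete intersection curve ($C=T$ if $d=1$). By \eqref{eq:KM} we get $t=1/a$ and $L_t^{r+1}\cdot\Gamma_C=0$.
\end{step}

\begin{step}
We prove (1). Regard the $b_\lambda$ as sections of $\O_X(B_X)$. Their pullbacks to $\Gamma$ generate an invertible subsheaf isomorphic to $\varphi^*\O_T(B)$. Thus $\pi^*B_X\sim\varphi^*B+E$, where $E$ is an effective Cartier divisor which does not dominate $T$.

The function $D\mapsto\pi^*D\cdot L_t^r\cdot\Gamma_C$ is non-negative on effective divisors of $X$. Applying it to the pseudo-effective divisor $A-tB_X$, we get
$$0\le(L_t-tE)\cdot L_t^r\cdot\Gamma_C=-t\,E\cdot L_t^r\cdot\Gamma_C.$$
Suppose that $E\ne0$. Since $\varphi$ is flat, $\varphi(E)$ has codimension one and meets $C$. Then $E|_{\Gamma_C}$ is a non-zero effective divisor supported in fibers, on which $L_t$ is ample. This contradicts the inequality.

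So $E=0$, and the $b_\lambda$ have no common zero on $X$. They define a morphism whose fiber over a Chow form is contained in the support of the corresponding $r$-dimensional cycle. Its Stein factorization $g:X\to Y$ is therefore equidimensional, and $k(Y)=K$.

From now on $B$ also denotes the ample divisor on $Y$ with $g^*B\sim B_X$. The open subset $X_1:=g^{-1}(Y_\reg)$ is big, and $g$ is flat on it. Hence the birational morphism $T\to Y$ has a section over $Y_\reg$, and is an isomorphism there. It follows that $X_1\subseteq X_0$ and $\E_m\cong\W_{am}(-mB)$. Moreover $\pi^*P\sim aL_t$, so $P$ is non-negative on curves meeting a very general fiber of $g$.
\end{step}

\begin{step}
We prove (2), and show that $c_1(\E_m)\equiv0$.

Let $x\in X$ be a closed point. The intersection of $r$ general hypersurfaces through $x$ is smooth and quasi-finite over $Y$ at $x$. So the complete local ring of $Y$ at $g(x)$ has a finite regular extension, and its class group is torsion. Thus $Y$ is $\Q$-factorial.

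Set $\V_m:=g_*\O_X(mP)$. Let $C\to Y_\reg$ be a smooth projective curve which passes through a very general point and avoids the non-free locus of $\V_m$. We claim that
\begin{equation}\label{eq:antinef}
(\V_m|_C)^*\text{ is nef.}
\end{equation}
The divisor $P$ is nef on the variety $X_C:=X\times_YC$, and $P^{r+1}\cdot X_C=0$ by \eqref{eq:KM}. If the claim fails, then after replacing $C$ by a finite cover, $\V_m|_C$ has a line subbundle $\O_C(G)$ with $\deg G>0$. Then $mP-G$ has a non-zero section on $X_C$, while $(mP-G)\cdot P^r<0$. This is impossible.

The class $\alpha:=P^r\cdot B^{d-1}$ is movable, and it satisfies $P\cdot\alpha=0$ and $B\cdot\alpha>0$. Apply Proposition \ref{prop:ss}. Since $t=1/a$, we have $a\mu=B\cdot\alpha$, so $c_1(\E_m)\cdot\alpha=0$. Also $g^*K_Y\cdot\alpha=M\cdot\alpha=0$.

Let $D$ be $K_Y$ or $-c_1(\V_m)$. We have shown that $D\cdot B^{d-1}=0$. By Corollary \ref{cor:psef} and \eqref{eq:antinef}, $D\cdot H^{d-1}\ge0$ for every ample $H$ on $Y$. If $d\ge2$, taking $H=B\pm\e D$ gives $D^2\cdot B^{d-2}=0$. Hence $D\equiv0$ by the Hodge index theorem. For $d=1$ this is clear.
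\end{step}

\begin{step}
Let $S\subseteq X$ be a very general complete intersection surface of members of $|A|$, with $S=X$ if $n=2$. Then $S\setminus X_1$ is finite and all $\E_m|_S$ are locally free. We show that
\begin{equation}\label{eq:c2}
c_2(\E_m|_S)\le O(m^{r+1}).
\end{equation}

Let $\Sigma\subseteq S\times X$ be the closure of $(S\cap X_1)\times_YX$. It is a variety of dimension $r+2$. We pull back $P$ from the second factor. The divisor $B$ may be pulled back from either factor. We claim that
\begin{equation}\label{eq:ind}
(P+(r+2)B)\cdot P^{j-1}\cdot W\ge0
\end{equation}
for every subvariety $W\subseteq\Sigma$ of dimension $j\ge1$.

If $W$ does not dominate $S$, then $B^2\cdot W\equiv0$. Hence
$$(P+jB)\cdot P^{j-1}\cdot W=(aA)^j\cdot W\ge0
\quad\text{and}\quad
B\cdot P^{j-1}\cdot W=B\cdot(aA)^{j-1}\cdot W\ge0,$$
which gives \eqref{eq:ind}. If $W$ dominates $S$, then $P$ is non-negative on curves through a very general point of $W$. So $P|_W$ is pseudo-effective, and \eqref{eq:ind} follows by induction on $j$.

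A general member of $|B|_S|$ lies in $X_1$, so $B\cdot P^{r+1}\cdot\Sigma=0$ by \eqref{eq:KM}. Thus \eqref{eq:ind} for $W=\Sigma$ says that $P^{r+2}\cdot\Sigma\ge0$.

For $m\gg0$, the sheaf $\O_\Sigma(mP)$ has no higher direct images on $S$. Its direct image is torsion free and agrees with $\E_m|_S$ on $S\cap X_1$, so it is a subsheaf of $\E_m|_S$ of finite colength. By the Riemann--Roch theorem,
$$\rk(\E_m)\chi(\O_S)-c_2(\E_m|_S)\ge\chi(\Sigma,mP)\ge-O(m^{r+1}).$$
Since $\rk\E_m=O(m^r)$, this proves \eqref{eq:c2}.
\end{step}

\begin{step}
We prove (3). By Step 3, every $\E_m$ is numerically flat on a very general complete intersection curve in $S$. So these sheaves, and tensor products of their Frobenius pullbacks, are strongly $A$-semistable on $S$ and, after taking double duals, on $X$.

Fix $m$. We claim that there is an $\e>0$ such that, for $l:=\lfloor\e q\rfloor$ and $e\gg0$, the map
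$$\G:=(F^{e*}\E_m\otimes\E_l)|_S\to\E_{qm+l}|_S,\qquad s\otimes h\mapsto s^qh,$$
is injective. This is a statement about the geometric generic fiber $\Sigma_{\bar\zeta}$ of $\Sigma\to S$, which is integral. Take the $\mathbb Z^r$-valued valuation $v$ given by a flag at a smooth point of $\Sigma_{\bar\zeta}$. The space $H^0(\Sigma_{\bar\zeta},mP)$ has a basis $\{s_i\}$ with distinct values, and there is a constant $c$ such that $\|v(h)\|\le cl$ for all $0\ne h\in H^0(\Sigma_{\bar\zeta},lP)$ \cite[Section 1]{LM09}. If $2c\e<1$, the non-zero terms of a sum $\sum s_i^qh_i$ have distinct values. This proves the claim.

Both bundles are strongly semistable with $c_1\equiv0$. Hence $\G$ is saturated, and the quotient is strongly semistable with $c_1\equiv0$. By (L1),
$$c_2(\E_{qm+l}|_S)\ge c_2(\G)\ge q^2\rk(\E_l)\,c_2(\E_m|_S)\ge0.$$
The factor $q^2\rk(\E_l)$ grows like $q^{r+2}$. So \eqref{eq:c2} forces $c_2(\E_m|_S)=0$, and $\E_m$ is numerically flat by (L2).

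Finally, the evaluation map $\W_a\to\O_X(aA)$ is surjective because $aA$ is free. So $\O_X(P)$ is a quotient of $\E_1$, and $P$ is nef. It is $g$-ample by its definition.\qedhere
\end{step}
\end{proof}

\begin{thm}\label{thm:bundle}
The morphism $g$ of Theorem \ref{thm:flat} has irreducible fibers and satisfies $(2)$ and $(3)$ of Theorem \ref{thm:main}.
\end{thm}

\begin{proof}
Set $X_1:=g^{-1}(Y_\reg)$, $\E_0:=\O_X$ and
$$p_1:\cZ:=\mathrm{Proj}_X\bigoplus_{m\ge0}\E_m\to X.$$
Over $X_1$, this is the first projection of $X_1\times_YX_1$.

\setcounter{step}{0}
\begin{step}
We show that $p_1$ is a fiber bundle, by the Tannakian argument used in \cite{Zha26}. The maps $\mathrm{Sym}^m\E_1\to\E_m$ are generically surjective, hence surjective by (L3). So $\bigoplus\E_m$ is a graded algebra in the Tannakian category generated by $\E_1$.

Take the fiber functor at a general closed point $x$. It identifies this category with the representations of an affine group scheme $G$ of finite type. The inverse equivalence is given by twisting with a $G$-torsor $Q\to X$. Therefore $\cZ\cong Q\times^GF$, where $F=\cZ_x$ is a general fiber of $g$. The variety $F$ is a local complete intersection, so $\cZ$ is integral and Cohen--Macaulay.
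\end{step}

\begin{step}
We extend the second projection to $\cZ$. Let $\widetilde{\cZ}$ be the normalization of the closure of $X_1\times_YX_1$ in $X\times X$. Its fibers over the first factor have dimension at most $r$, so the preimage of $X_1$ is big. Hence the direct image of $\mathrm{pr}_2^*\O_X(amA)$ from $\widetilde{\cZ}$ to the first factor is reflexive, and it contains $\W_{am}=\E_m(mB)$.

It follows that $\bigoplus\W_{am}$ is a finite module over $\O_X\otimes\mathrm{Sym}\,H^0(X,aA)$. Thus the second projection extends to a morphism $p_2:\cZ\to X$, and $(p_1,p_2):\cZ\to X\times X$ is finite.
\end{step}

\begin{step}
We construct $\Y$. Over $Y_\reg$, the pair $(p_1,p_2)$ is an equivalence relation. Its identity, inverse and composition maps are defined on big open subsets of the Cohen--Macaulay varieties $X$, $\cZ$ and $\cZ\times_{p_2,X,p_1}\cZ$. Their composites with the finite morphism $\cZ\to X\times X$ are defined everywhere. Hence the three maps extend uniquely, and the groupoid axioms hold by density. In particular, $p_2$ is flat.

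Let $\Y:=[X/\cZ]$. By Artin's theorem \cite[Tag 06FI]{Stacks}, this is an algebraic stack, $X\to\Y$ is an fppf covering, and $X\times_\Y X=\cZ$. By Step 1, $X\to\Y$ is a fiber bundle. The diagonal of $\Y$ is finite by Step 2. Since $X$ is smooth and proper, so is $\Y$. The equality $gp_1=gp_2$ gives a morphism $\Y\to Y$, which is an isomorphism over $Y_\reg$.

The orbits $p_2(\cZ_x)$ are closed and irreducible of dimension $r$, and they partition the fibers of $g$. These fibers are connected of dimension $r$, so each of them is a single orbit. Consequently the coarse moduli space of $\Y$ is finite and birational over the normal variety $Y$, and thus equals $Y$.
\end{step}

\begin{step}
Assume that $\chi(F,\O_F)=\pm1$. The stabilizer of a closed point $x\in X$ is a finite group scheme acting freely on $\cZ_x\cong F$. Its order divides $\chi(F,\O_F)$ \cite[\S12, Theorem 2]{Mum70}, so it is trivial. Hence $\Y$ is an algebraic space, and $\Y=Y$.\qedhere
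\end{step}
\end{proof}

In the rest of this section we give corollaries and an example.

\begin{cor}\label{cor:mor}
Let $f:X\to Y'$ be a separable morphism between smooth projective varieties with $f_*\O_X=\O_{Y'}$. If $-K_X$ is nef and $Y'$ is not uniruled, then $f$ coincides with the morphism $g$ of Theorem \ref{thm:main}. In particular, $K_{Y'}\equiv0$ and $f$ is a fiber bundle.
\end{cor}

\begin{proof}
The morphism $fp_2$ contracts a general fiber of the bundle $p_1$, hence every fiber. So $f$ contracts the fibers of $g$, and $f=\beta g$ for a birational morphism $\beta:Y\to Y'$. As $Y'$ is smooth, $K_Y=\beta^*K_{Y'}+E$, where $E\ge0$ is supported on the whole exceptional locus. Since $K_Y\equiv0$ and $K_{Y'}$ is pseudo-effective, we have $E=0$. Thus $\beta$ is an isomorphism.
\end{proof}

\begin{cor}\label{cor:nu}
In the situation of Theorem \ref{thm:main}, we have
$$\kappa(X,-K_X)\le\nu(X,-K_X)\le\dim X-\dim Y.$$
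\end{cor}

\begin{proof}
We may assume that $d,r>0$ and that $k$ is uncountable. The divisor $D:=P-K_X$ is nef and $g$-ample. By Proposition \ref{prop:ss}, $D\cdot P^r\cdot B^{d-1}=0$. Hence $D$ is not big on $g^{-1}(C)$, where $C$ is a general complete intersection curve for a multiple of $B$. That is, $D^{r+1}\cdot B^{d-1}=0$.

Since $D^r\cdot B^d>0$, the Khovanskii--Teissier inequalities give $D^{r+j}\cdot B^{d-j}=0$ for $1\le j\le d$. The divisor $D+B=aA-K_X$ is ample, and
\[0\le(-K_X)^{r+1}\cdot(D+B)^{d-1}\le D^{r+1}\cdot(D+B)^{d-1}=0.\qedhere\]
\end{proof}

\begin{rem}\label{rem:sep}
A rational fibration over a curve is always separable \cite[Lemma 7.2]{Bad01}. If $-K_X$ is nef and $f$ is a rational fibration of relative dimension one over a non-uniruled variety, then its generic fiber is a regular projective curve of genus at most one. Such a curve is smooth when $p\ge5$ (see \cite{Tat52,PW22}). So for $\dim X\le3$ and $p\ge5$, Theorem \ref{thm:main} applies to every rational fibration over a non-uniruled variety.
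\end{rem}

\begin{eg}\label{eg}
The variety $Y$ can be singular, even when $g$ is an MRC fibration with smooth general fibers. Let $p$ be odd, let $E$ be a supersingular elliptic curve, and let $F$ be the Kummer K3 surface of $E\times E$. It is unirational \cite{Shi77}. For points $e_1,e_2\in E$ of order two, the map $(x,y)\mapsto(-x+e_1,y+e_2)$ induces a fixed point free involution $\iota$ of $F$.

Let $J$ be an ordinary abelian surface, and set
$$g:X:=(J\times F)/\langle(-1,\iota)\rangle\to Y:=J/\langle-1\rangle.$$
Then $X$ is smooth and $K_X\equiv0$. The surface $Y$ is not uniruled, since its resolution is a K3 surface which is not supersingular. Thus $g$ is the MRC fibration of $X$, and $Y$ has sixteen nodes. By Corollary \ref{cor:mor}, $g$ is not birationally equivalent to any morphism from $X$ onto a smooth projective surface. Here $\Y=[J/\langle-1\rangle]$ and $\chi(F,\O_F)=2$.
\end{eg}

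\section{Questions}

Separability was used to ensure that $X_\eta$ is geometrically integral and that $X_\eta\otimes_Kk(X)$ is regular. It is not needed for Theorem \ref{thm:threshold}. For morphisms to abelian varieties, local triviality holds without it \cite{FZ26}.

\begin{ques}
Does Theorem \ref{thm:main} hold for inseparable rational fibrations?
\end{ques}

In characteristic zero, the structure theorem extends to klt pairs after a quasi-\'etale cover \cite{MW25}.

\begin{ques}
Is there a version of Theorem \ref{thm:main} for strongly $F$-regular pairs $(X,\Delta)$ such that $-(K_X+\Delta)$ is nef?
\end{ques}

\end{document}
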